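# The sharp growth condition for Lipschitz regularity of scalar minimizers with (p,q)-growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that scalar local minimizers of autonomous, $p$-elliptic convex functionals with $q$-growth are locally Lipschitz whenever $\frac1p-\frac1q\le\frac1{n-1}$. Beyond this range minimizers can be unbounded. In dimensions two and three no further assumption is made. In higher dimensions we assume that the integrand is doubling, as in the optimal boundedness theorem of Hirsch and Schäffner. For bounded minimizers no relation between $p$ and $q$ is needed if $n\le3$, or if the integrand satisfies the $\Delta_2$ and $\nabla_2$ conditions. For integrands that are $\alpha$-Hölder in $x$, we prove that bounded minimizers are Lipschitz when $q<p+\alpha$. All results allow a Lipschitz obstacle.

## 1. Introduction

Let $n\ge2$, $1<p\le q<\infty$ and $\langle z\rangle=(1+|z|^2)^{1/2}$. Let $\Omega\subset\mathbb R^n$ be open and $F:\mathbb R^n\to\mathbb R$ convex. The obstacle $\psi$ is either locally Lipschitz in $\Omega$ or identically $-\infty$ (the unconstrained case).

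A *local minimizer* is a function $u\in W^{1,1}_{\rm loc}(\Omega)$ with $u\ge\psi$ and $F(Du)\in L^1_{\rm loc}$ such that
$$\int_{\operatorname{supp}(v-u)}F(Du)\,dx\le\int_{\operatorname{supp}(v-u)}F(Dv)\,dx$$
for all $v\in W^{1,1}_{\rm loc}$ with $v\ge\psi$ and $\operatorname{supp}(v-u)\Subset\Omega$.

Marcellini [21, 22] introduced the class
$$\nu\langle z\rangle^{p-2}I\le D^2F(z)\le L\langle z\rangle^{q-2}I.\tag{M}$$
The basic problem of the theory is to find the pairs $(p,q)$ for which all local minimizers are locally Lipschitz. Once the gradient is bounded, the equation is uniformly elliptic and the classical theory applies.

### Previous results

- Marcellini [22] proved Lipschitz regularity for $q/p<1+2/n$. The best general bound is $q/p<1+2/(n-1)$, for $n\ge3$, due to Bella and Schäffner [4, 5].
- For bounded minimizers the known sufficient condition is $q<p+2$; see [1] and the account in [12]. De Filippis [12] showed that gradient bounds can fail when the ellipticity ratio grows faster than quadratically. Her examples have linear growth.
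- Giaquinta [16] and Marcellini [22] found unbounded minimizers. These exist whenever the condition
$$\frac1p-\frac1q\le\frac1{n-1}\tag{1.1}$$
fails. Hirsch and Schäffner [19] proved that (1.1) implies local *boundedness* for doubling integrands.
- Larger gaps were reached for special structures. Bounded minimizers of orthotropic functionals are Lipschitz [6, 7]. De Filippis, Koch and Kristensen [13] assume that $D^2F$ is bounded by a suitable power of $|DF|$, and then need no gap bound for $n\le3$.
- For non-autonomous obstacle problems, De Filippis [11] proved higher integrability when $q/p<1+\alpha/n$, and Lipschitz regularity for Sobolev coefficients and $\psi\in W^{2,\infty}$. Both results assume that there is no Lavrentiev gap. For Lipschitz obstacles see also [25]. Without obstacle, De Filippis and Mingione [14] proved Schauder estimates for $q/p<1+\alpha/n$.

### New results

Our basic assumptions are weaker than (M), since no upper bound on $D^2F$ is required:
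$$F(z)-\nu(\mu_0^2+|z|^2)^{p/2}\ \text{ is convex for some }\nu>0,\ \mu_0\in[0,1],\tag{E}$$
$$F(z)\le L\langle z\rangle^q.\tag{G}$$
We also use the standard $\Delta_2$ (doubling) and $\nabla_2$ conditions at infinity:
$$F(2z)\le LF(z)\quad\text{for large }|z|,\tag{$\Delta$}$$
$$F(\Lambda z)\ge2\Lambda F(z)\quad\text{for some }\Lambda>1\text{ and all large }|z|.\tag{$\nabla$}$$

**Theorem A.** *Assume (E), (G) and (1.1). If $n\ge4$, assume also $(\Delta)$. Then every local minimizer is locally Lipschitz.*

In particular $q$ is arbitrary when $p\ge n-1$. For $n=3$ and $p=2$, the general results above require $q<4$. The theorem is new already for smooth $F$ and no obstacle.

**Theorem B.** *Assume (E), (G) and one of the following:*

1. *$n\le3$;*
2. *$(\Delta)$ and $(\nabla)$;*
3. *$(\Delta)$ and (1.1);*
4. *(M) and $q/p<1+4/(n-1)$.*

*Then every locally bounded local minimizer is locally Lipschitz. If $B_{4R}\Subset\Omega$, then $\|Du\|_{L^\infty(B_R)}$ is bounded in terms of $n$, $F$, $R^{-1}\operatorname{osc}_{B_{4R}}u$ and $\|D\psi\|_{L^\infty(B_{4R})}$.*

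Cases 1 and 2 involve no gap condition. Condition (E) implies, with $\kappa=\max\{2,p\}$ and a different $\nu$,
$$F(z)+F(z')-2F\Big(\frac{z+z'}2\Big)\ge\nu|z-z'|^\kappa(1+|z|+|z'|)^{p-\kappa}.\tag{E$'$}$$
In cases 2 and 3 we use only (E′), for some $\kappa\ge\max\{2,p\}$. So case 2 covers every coercive finite sum $\sum_i|A_iz|^{p_i}$, with arbitrary matrices $A_i$ and exponents $p_i>1$.

**Theorem C (sharpness).**

*(a) If (1.1) fails, then $F(z)=\langle z\rangle^p+\langle z_n\rangle^q$ has an unconstrained local minimizer that is not locally bounded. This $F$ satisfies (E), (G), $(\Delta)$ and $(\nabla)$, and also (M) if $q\ge2$.*

*(b) If $q<2$ and $q/p>1+2/(n-1)$, then some smooth $F$ satisfying (M), $(\Delta)$ and $(\nabla)$ has such a minimizer.*

Part (a) is a version of the Giaquinta–Marcellini example. Theorems A and C, together with [5], determine the critical exponent of the class (M) for $n\le3$, and of its doubling subclass for all $n$. It is
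$$q_*=\max\Big\{\frac{p(n-1)}{n-1-p},\ \frac{p(n+1)}{n-1}\Big\}\quad\text{if }p<n-1,\qquad q_*=\infty\quad\text{if }p\ge n-1.$$
Unconstrained minimizers are Lipschitz for $q<q_*$ and can be unbounded for $q>q_*$.

The last theorem concerns the non-autonomous setting of [11].

**Theorem D.** *Let $F(x,z)$ be a Carathéodory integrand that is convex and $C^1$ in $z$ and satisfies (E′) uniformly in $x$. Suppose that, for some $\alpha\in(0,1]$,*
$$0\le F(x,z)\le L\langle z\rangle^q,\qquad|D_zF(x,z)-D_zF(y,z)|\le L|x-y|^\alpha\langle z\rangle^{q-1}.$$
*A local minimizer $u$ of $\int F(x,Du)\,dx$ is locally Lipschitz if either*

*(a) $u$ is locally bounded and $q<p+\alpha$, or*

*(b) $q/p<1+\alpha/n$.*

No assumption on the Lavrentiev gap is made. Part (a) was known for special structures such as double phase integrals [10]. As a dimension-free condition it is sharp up to the endpoint [2, 15]. Without obstacle, (b) is the Lipschitz bound of [14], for which we obtain a short proof.

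We do not know whether $(\Delta)$ can be removed from Theorem A when $n\ge4$.

### Method

We estimate the stress $DF(Du)$ before the gradient.

- Section 3 shows that $DF(Du)\in L^m$ for some $m>n-1$ implies a gradient bound, for any gap.
- Section 4 proves that $F^*(DF(Du))\in L^2$ for bounded solutions, for any gap. This settles $n\le3$.
- Section 5 compares $u$ with its Hopf–Lax transforms and obtains $DF(Du)\in L^m$ for every $m$ in cases 2 and 3 of Theorem B.

Several tools come from earlier work. Convex duality was used for $(p,q)$-growth in [8, 13], and Sobolev inequalities on well-chosen spheres in [3, 4, 19]. De Giorgi iteration with fractional derivatives appears in [14]. The divergence identity behind Section 4 is classical; compare [18]. The Jacobian bound in Section 5 is an Alexandrov–Bakelman–Pucci argument as in [24].

## 2. Setting for the a priori estimates

In Sections 2–5, $F$ is smooth and satisfies (E′), (G), $D^2F>0$, $F(0)=0$ and $DF(0)=0$. Increasing $q$ slightly if necessary, we assume $p<q$. Put
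$$d=n-1,\qquad\theta=\frac1p-\frac1q>0,\qquad q'=\frac q{q-1},$$
$$\sigma(z)=DF(z),\qquad e(z)=\sigma(z)\cdot z-F(z)=F^*(\sigma(z))\ge0,$$
$$\mathcal B(z,z')=(\sigma(z)-\sigma(z'))\cdot(z-z').$$
Here $F^*$ is the Legendre transform. Young's inequality reads $\sigma(z)\cdot z'\le e(z)+F(z')$.

Both $F(z)$ and $e(z)$ are at least $F(z)-2F(z/2)$, and (G) gives $F^*(\zeta)\ge c|\zeta|^{q'}-C$. Hence (E′) yields
$$|z|^p\le C(1+F(z)),\qquad|z|^p+|\sigma(z)|^{q'}\le C(1+e(z)),\tag{2.1}$$
$$\mathcal B(z,z')\ge c|z-z'|^\kappa(1+|z|+|z'|)^{p-\kappa}.\tag{2.2}$$

Fix $U,\ell\ge1$. The obstacle $\psi$ is smooth with $|D\psi|\le\ell$. The function $u\ge\psi$ is Lipschitz and $C^1$ in $B_3$, with $|u|\le U$. We write
$$\sigma=\sigma(Du),\qquad e=e(Du),\qquad f=F(Du).$$
We assume that $\operatorname{div}\sigma\le0$ weakly in $B_3$, and that $u$ is smooth with $\operatorname{div}\sigma=0$ in the open set $O=\{u>\psi\}$. Outside $O$ we have $Du=D\psi$, so $|Du|\le\ell$ there.

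Constants depend only on $n$, $U$, $\ell$, the constants in the hypotheses on $F$, and auxiliary exponents. They never depend on the smoothness of $F$ or $\psi$, or on the Lipschitz constant of $u$.

We use the usual iteration lemma [17, Lemma 7.1]. Let $K\ge1$, and suppose that $y_{j+1}\le KC^jy_j^{1+\varepsilon}$ whenever $y_j\le1$. Then $y_j\to0$ provided $y_0\le c(C,\varepsilon)K^{-1/\varepsilon}$.

**Lemma 2.1.** $\int_{B_2}(e+f)\le C$.

*Proof.* Choose $\varphi$ equal to $U+1$ on $B_2$ and to $-U-1$ near $\partial B_3$, with $|D\varphi|\le C$. Testing with $(\varphi-u)_+$ gives
$$\int_{\{u<\varphi\}}(e+f)\le\int_{\{u<\varphi\}}\sigma\cdot D\varphi\le\frac12\int_{\{u<\varphi\}}\big(e+F(2D\varphi)\big).\qquad\square$$

**Lemma 2.2.** *Let $v$ be Lipschitz in $B_R\subset B_3$, with $\operatorname{div}\sigma(Dv)\ge0$ weakly in $\{v>u\}$. Let $w=(v-u)_+$. If $\eta\ge0$ is Lipschitz and vanishes on $\partial B_R$, then*
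$$\int_{\{w>0\}}\eta\,\mathcal B(Du,Dv)\le\int_{B_R}|D\eta|\,\big(|\sigma(Du)|+|\sigma(Dv)|\big)\,w.$$

*Proof.* Test the inequalities for $u$ and $v$ with $\eta w$ and subtract. $\square$

**Lemma 2.3.** *Let $1<m<\infty$, $1\le t<\infty$ and $0<\gamma<1+\frac1d-\frac1m-\frac1t$. There is $\beta\in(0,1)$ with the following property. Let $1\le r<R\le2$, and let $g\in L^m(B_R)$ and $w\in W^{1,t}(B_R)$ be nonnegative. Then there is a Lipschitz $\eta\ge0$, equal to $1$ on $B_r$ and to $0$ on $\partial B_R$, such that*
$$\int_{B_R}|D\eta|\,g\,w\le\frac C{(R-r)^C}\,\|g\|_{m}\,\|w\|_1^\beta\,\|w\|_{W^{1,t}}^{1-\beta}\,|\{w>0\}|^\gamma.$$

*Proof.* Let $\Sigma=\partial B_\rho$ with $1\le\rho\le2$. Let $1\le s<\infty$ satisfy $\gamma_s:=\frac1s+\frac1d-\frac1t\ge0$. Then
$$\|w\|_{L^s(\Sigma)}\le C\|w\|_{W^{1,t}(\Sigma)}\,\mathcal H^d(\Sigma\cap\{w>0\})^{\gamma_s}.$$
This follows from Hölder's inequality and the Sobolev embedding of $W^{1,t_0}(\Sigma)$, where $\frac1{t_0}=\min\{1,\frac1s+\frac1d\}$.

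Take $s>m'$ and define $\beta$ by $\frac1{m'}=\beta+\frac{1-\beta}s$. If $s$ is close to $m'$, then $(1-\beta)\gamma_s\ge\gamma$. Interpolation gives
$$\int_\Sigma gw\le C\|g\|_{L^m(\Sigma)}\|w\|_{L^1(\Sigma)}^\beta\|w\|_{W^{1,t}(\Sigma)}^{1-\beta}\,\mathcal H^d(\Sigma\cap\{w>0\})^\gamma.$$

Consider the four functions $g^m$, $w$, $w^t+|Dw|^t$ and $\mathbf 1_{\{w>0\}}$. Let $G$ be the set of $\rho\in(r,R)$ for which the integral of each over $\partial B_\rho$ is at most $8/(R-r)$ times its integral over $B_R$. By Chebyshev's inequality, $|G|\ge(R-r)/2$. The function $\eta(x)=|G\cap(|x|,R)|/|G|$ has the required properties. $\square$

## 3. An integrable stress gives a bounded gradient

Let $\xi$ range over the $2n$ signed coordinate vectors, and put
$$Y(k,r)=\sum_\xi\int_{B_r}(\partial_\xi u-k)_+.$$
Fix $1\le r<R\le3$ and $1\le k<k'\le2k$. Set
$$\delta=\frac{R-r}4,\qquad\mu=\frac{Y(k,R)}{k'-k}.$$
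For a fixed $\xi$ and $0<s\le\delta$, define on $B_{R-\delta}$
$$w_s=\big(u(\cdot+s\xi)-u-k's\big)_+,\qquad A_s=\{w_s>0\},\qquad Z_s=1+|Du|+|Du(\cdot+s\xi)|.$$
The next lemma holds for every Lipschitz function $u$ on $B_R$.

**Lemma 3.1.** *For $0<s\le\delta$,*
$$|A_s|\le\mu,\qquad\int_{A_s}Z_s\le Ck\mu,\qquad\|w_s\|_1\le Ck\mu\min\{s,\mu^{1/n}\}.\tag{3.1}$$
*For $0<t\le\delta$,*
$$\int_{B_r}(\partial_\xi u-k')_+\le\frac{\|w_t\|_1}t+\sum_{i\ge1}\int_{B_{r+\delta}}|Dw_{2^{-i}t}|.\tag{3.2}$$

*Proof.* Integrating along segments gives
$$\int_{B_{R-\delta}}\big(u(\cdot+s\xi)-u-ks\big)_+\le sY(k,R).$$
Therefore $|A_s|\le\mu$ and $\|w_s\|_1\le sk\mu$. The bound on $Z_s$ follows from $|Du|\le nk+\sum_\xi(\partial_\xi u-k)_+$. Thus $\|w_s\|_{W^{1,1}}\le Ck\mu$, and Sobolev's inequality gives $\|w_s\|_1\le C|A_s|^{1/n}k\mu$. This proves (3.1).

All real numbers $a,b$ satisfy
$$a_+\le\Big(\frac{a+b}2\Big)_++|a_+-b_+|.$$
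This is trivial if $a\le0$ or $b\le0$, and otherwise follows from $a-\frac{a+b}2=\frac{a-b}2$. Apply it to two consecutive difference quotients of $u$, each decreased by $k'$. For $s\le\delta/2$ and $x\in B_r$ we get
$$\frac{w_s(x)}s\le\frac{w_{2s}(x)}{2s}+\frac{|w_s(x+s\xi)-w_s(x)|}s.$$
The integral of the last term over $B_r$ is at most $\int_{B_{r+\delta}}|Dw_s|$. Now sum over $s=2^{-i}t$. Since $w_s/s\to(\partial_\xi u-k')_+$ boundedly a.e., (3.2) follows. $\square$

**Proposition 3.2.** *If $\|\sigma\|_{L^m(B_{3/2})}\le N$ for some finite $m>n-1$, then $\sup_{B_1}|Du|\le C(m,N)$.*

*Proof.* Let $R\le3/2$ and $k\ge\ell$. If $x\in A_s$, then
$$u(x+s\xi)>\psi(x)+\ell s\ge\psi(x+s\xi).$$
So $v=u(\cdot+s\xi)-k's$ solves the equation in $A_s$, and Lemma 2.2 applies.

Choose the cutoff by Lemma 2.3, with radii $r+\delta<R-\delta$, $t=1$ and $0<\gamma<\frac1d-\frac1m$. By (2.2), $p\ge1$ and (3.1),
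$$\int_{B_{r+\delta}}|Dw_s|^\kappa Z_s^{1-\kappa}\le C\delta^{-C}s^\beta k\mu^{1+\gamma}.$$
Hölder's inequality and (3.1) give
$$\int_{B_{r+\delta}}|Dw_s|\le\Big(\int_{B_{r+\delta}}|Dw_s|^\kappa Z_s^{1-\kappa}\Big)^{1/\kappa}\Big(\int_{A_s}Z_s\Big)^{1-1/\kappa}\le C\delta^{-C}s^{\beta/\kappa}k\mu^{1+\gamma/\kappa}.$$
This is summable over dyadic $s$. Using (3.2) with $t=\delta$ and summing over $\xi$, we obtain
$$Y(k',r)\le C\delta^{-C}k\mu\big(\mu^{1/n}+\mu^{\gamma/\kappa}\big).$$

For $M\ge\ell$ put $k_j=(2-2^{-j})M$, $r_j=1+2^{-j-1}$ and $y_j=Y(k_j,r_j)/M$. At step $j$ we have $\mu=2^{j+1}y_j$. Hence $y_{j+1}\le C^{j+1}y_j^{1+\varepsilon}$ whenever $y_j\le1$, with $C$ and $\varepsilon>0$ independent of $M$.

Lemma 2.1 and (2.1) give $y_0\le C/M$. For a large constant $M$ it follows that $y_j\to0$. Thus $\partial_\xi u\le2M$ in $B_1$ for every $\xi$. $\square$

## 4. A stress estimate for every gap

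In this section we also assume
$$D^2F(z)\ge c\langle z\rangle^{p-2}I\qquad\text{for }|z|\ge2.\tag{4.1}$$

**Proposition 4.1.** $\int_{B_{3/2}}e^2\le C$. *Consequently $\|\sigma\|_{L^{2q'}(B_{3/2})}+\|Du\|_{L^{2p}(B_{3/2})}\le C$.*

*Proof.* In $O$ let $A=D^2F(Du)$ and $V=(\sigma\cdot D)\sigma$. Since $D\sigma=AD^2u$ and $\operatorname{div}\sigma=0$,
$$V=A\,Df,\qquad V\cdot Du=\sigma\cdot De,\qquad\operatorname{div}V=\operatorname{tr}\big((AD^2u)^2\big)=|A^{1/2}D^2uA^{1/2}|^2\ge0.$$

Let $k_0=\max_{|z|\le\ell+2}F$. Take a smooth nondecreasing $\chi$ with $\chi=0$ on $(-\infty,k_0]$, $\chi=1$ on $[k_0+1,\infty)$ and $\chi'\le2$. Then $\chi(f)$ vanishes near the contact set.

Let $h=1+U^2-u^2\ge1$. Let $\eta=\zeta^N$, where $N\ge2q$ is a fixed integer and $\zeta\in C_c^\infty(B_2;[0,1])$ equals $1$ on $B_{3/2}$. Testing $\operatorname{div}V\ge0$ with $\chi(f)h\eta$ gives
$$\int\chi'h\eta\,ADf\cdot Df\le-\int\chi h\,V\cdot D\eta+2\int\chi\eta u\,\sigma\cdot De.$$
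Integrate both terms on the right by parts along $\sigma$. Using $\operatorname{div}\sigma=0$ and $\sigma\cdot Du=e+f$, we find
$$\begin{aligned}2\int\chi\eta\,e(e+f)+\int\chi'h\eta\,ADf\cdot Df\le{}&\int\chi\big[h\,D^2\eta\,\sigma\cdot\sigma-2u(2e+f)\,\sigma\cdot D\eta\big]\\&+\int\chi'\,(\sigma\cdot Df)\,(h\,\sigma\cdot D\eta-2\eta ue).\end{aligned}$$

Where $\chi'(f)\ne0$ we have $2\le|Du|\le C$. There $\sigma$ and $e$ are bounded, and $A\ge cI$ by (4.1). Also $|D\eta|^2\le C\eta$. So the last integral is at most $\int\chi'h\eta\,ADf\cdot Df+C$.

By (2.1) and Young's inequality, $|\sigma|/\zeta\le\varepsilon e+C_\varepsilon\zeta^{-q}$ for $0<\varepsilon<1$. Hence the first integral on the right is at most
$$C\int\chi\eta\Big[\frac{|\sigma|^2}{\zeta^2}+(e+f)\frac{|\sigma|}\zeta\Big]\le C\varepsilon\int\chi\eta\,e(e+f)+C_\varepsilon\int_{B_2}(1+e+f).$$
Choose $\varepsilon$ small, absorb, and use Lemma 2.1. Since $e\le C$ where $\chi(f)<1$, the bound on $e$ follows. The other two bounds follow from (2.1). $\square$

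**Corollary 4.2.** *If $n\le3$, or if (M) holds with $q/p<1+4/(n-1)$, then $\sup_{B_1}|Du|\le C$.*

*Proof.* If $n\le3$, then $2q'>n-1$ and Proposition 3.2 applies.

For $n\ge4$ we use the following case of Bella and Schäffner's local boundedness theorem for subsolutions [3]. Let $a(x)$ be symmetric with $a\ge cI$ and $|a|\in L^s(B_{3/2})$, where $s>(n-1)/2$. Then every Lipschitz $v\ge0$ with $\operatorname{div}(aDv)\ge0$ satisfies $\sup_{B_1}v\le C\|v\|_{L^1(B_{3/2})}$, where $C$ depends only on $n$, $s$, $c$ and $\|a\|_s$.

Take $a=\langle Du\rangle^{2-p}D^2F(Du)$ and $v=(\langle Du\rangle^p-\langle\ell+1\rangle^p)_+$. In $O$,
$$\operatorname{div}\big(aD\langle Du\rangle^p\big)=p\sum_iA\,D\partial_iu\cdot D\partial_iu\ge0.$$
Since $v$ vanishes near the contact set, it is a subsolution. By (M), $\nu I\le a\le L\langle Du\rangle^{q-p}I$. Proposition 4.1 bounds $\|a\|_s$ for $s=2p/(q-p)>(n-1)/2$. $\square$

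## 5. All moments of the stress

### The Hopf–Lax transform

For $x\in B_2$ and $0<\lambda\le1$ define
$$u^\lambda(x)=\max_{y\in\overline B_3}\Big[u(y)-\lambda F^*\Big(\frac{y-x}\lambda\Big)\Big].$$
The function $F^*$ is smooth, $F^*\ge0=F^*(0)$, and $DF^*=(DF)^{-1}$.

A maximizer $y$ satisfies $\lambda F^*((y-x)/\lambda)\le2U$, so $|y-x|\le C_0\lambda^{1/q}$. We consider only $\lambda$ with $C_0\lambda^{1/q}<1$. Then $y$ is an interior point, and therefore
$$x=y-\lambda\,\sigma(Du(y)).\tag{5.1}$$

As a maximum over a compact family of smooth functions, $u^\lambda(x)$ is locally Lipschitz in $(x,\lambda)$, and it is Lipschitz and semiconvex in $x$. At points of differentiability, every maximizer $y$ satisfies
$$Du^\lambda(x)=Du(y),\qquad\partial_\lambda u^\lambda(x)=F(Du(y)).\tag{5.2}$$

**Lemma 5.1.**

*(a) For a.e. $x\in B_2$ and all admissible $\lambda$,*
$$u^\lambda(x)-u(x)=\int_0^\lambda F(Du^s(x))\,ds\le2U,\qquad\liminf_{\lambda\to0}\frac{u^\lambda(x)-u(x)}\lambda\ge f(x).$$

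*(b) For every continuous $\Phi\ge0$ and $r<2$,*
$$\int_{B_r\cap\{|Du^\lambda|>\ell\}}\Phi(Du^\lambda)\le\int_{B_{r+C_0\lambda^{1/q}}}\Phi(Du).$$

*(c) If $k\ge\max_{|z|\le\ell}F$, then $v=u^\lambda-\lambda k$ satisfies $\operatorname{div}\sigma(Dv)\ge0$ weakly in $\{v>u\}$.*

*Proof.* (a) The identity follows from (5.2), Fubini's theorem and $u^\lambda\to u$ as $\lambda\to0$. For the lower limit, use $y=x+\lambda\sigma(Du(x))$ in the definition of $u^\lambda$.

(b) Let $\Gamma$ be the set of $y\in O$ that are maximizers for some $x\in\overline B_r$. Put $T(y)=y-\lambda\sigma(Du(y))$ and $A=D^2F(Du(y))$. On $\Gamma$ the second-order condition for a maximum gives $\lambda D^2u\le A^{-1}$.

Thus $DT=I-\lambda AD^2u$ is similar to the nonnegative symmetric matrix $I-\lambda A^{1/2}D^2uA^{1/2}$. By the equation, its trace is $n$. The arithmetic–geometric mean inequality gives $0\le\det DT\le1$ on $\Gamma$.

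By (5.1) and (5.2), almost every $x\in B_r$ with $|Du^\lambda(x)|>\ell$ equals $T(y)$ for some $y\in\Gamma$ with $Du(y)=Du^\lambda(x)$. The area formula proves (b).

(c) Let $x\in\{v>u\}$ have the maximizer $y=x+h$. Since $F^*(\zeta)+k\ge\ell|\zeta|$,
$$u(y)=v(x)+\lambda F^*(h/\lambda)+\lambda k>u(x)+\ell|h|\ge\psi(y).$$
So $y\in O$. Up to an additive constant, $u(\cdot+h)$ touches $v$ from below at $x$. If $v$ is twice differentiable at $x$, it follows that $D^2F(Dv):D^2v\ge0$ there. By Alexandrov's theorem this holds a.e. in $\{v>u\}$.

We pass to the weak form as in [20]. The mollifications $v_\varepsilon$ have bounded gradients and Hessians bounded below. Their first and second derivatives converge a.e. to those of $v$. Hence $\operatorname{div}\sigma(Dv_\varepsilon)$ is bounded below uniformly in $\varepsilon$, and its a.e. limit is nonnegative in $\{v>u\}$. Test with a nonnegative function and apply Fatou's lemma. $\square$

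### A level set inequality

For the rest of this section we assume
$$F(2z)\le C(1+F(z)).\tag{5.3}$$
By convexity, $e(z)\le F(2z)\le C(1+F(z))$. Put
$$S=\big(f/\langle Du\rangle\big)^{q'}.$$
Condition (G) gives $S\le Cf$. We need $S$ in order to reach the endpoint of (1.1).

**Lemma 5.2.** *There is $C_1$ such that, for $r<2$ and $k\ge C$, the functions $w_\lambda=(u^\lambda-u-\lambda k)_+$ satisfy*
$$\int_{B_r\cap\{e>C_1k\}}e+\int_{B_r\cap\{S>C_1k\}}f\le C\int_0^{2U/k}\int_{B_r\cap\{w_\lambda>0\}}\mathcal B(Du,Du^\lambda)\,dx\,\frac{d\lambda}\lambda.$$

*Proof.* We have
$$\mathcal B(z,z')=\big[e(z)+F(z')-\sigma(z)\cdot z'\big]+\big[e(z')+F(z)-\sigma(z')\cdot z\big],$$
and both brackets are nonnegative. Suppose that $F(z')\le2k$. Then $2\sigma(z)\cdot z'\le e(z)+F(2z')\le e(z)+Ck$. Also $|\sigma(z')|\le Ck^{1/q'}$ by (2.1) and (5.3). Therefore
$$\mathcal B(z,z')\ge\max\Big\{\tfrac12e(z)-Ck,\ F(z)-Ck^{1/q'}|z|\Big\}.\tag{5.4}$$

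Take $z=Du(x)$ and $C_1$ large. The right side of (5.4) is at least $e(x)/4$ if $e(x)>C_1k$, and at least $f(x)/2$ if $S(x)>C_1k$. In both cases $f(x)>k$.

By Lemma 5.1(a), for almost every such $x$ there is a first time $\lambda_x\in(0,2U/k]$ with $u^{\lambda_x}(x)-u(x)=k\lambda_x$. We have $w_\lambda(x)>0$ for $0<\lambda<\lambda_x$, and the mean of $F(Du^\lambda(x))$ over this interval is $k$.

So $F(Du^\lambda(x))\le2k$ on at least half of $(0,\lambda_x)$. This subset has measure at least $1/2$ with respect to $d\lambda/\lambda$. Apply (5.4) on it with $z'=Du^\lambda(x)$, and integrate in $x$. $\square$

### The bootstrap

Call a nonnegative function *controlled* if, for each $r<2$, its integral over $B_r$ is at most $C(r)$. The constant may depend on the quantities listed in Section 2. By Lemma 2.1, $e$ and $f$ are controlled.

**Lemma 5.3.** *Suppose that $e^b$ and $f^\tau$ are controlled, where $b,\tau\ge1$. Then $e^{1+a}$ and $fS^a$ are controlled whenever*
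$$0\le a<\tau\max\Big\{1-\frac1{q'b},\ 1+\frac1d-\frac{1+\theta}b\Big\}.\tag{5.5}$$

*Proof.* Fix $1\le r<R<2$; constants may now depend on $r$ and $R$. Let $k$ be large and $\lambda\le2U/k$. Lemma 5.1(b) gives
$$\int_{B_R}\big(e(Du^\lambda)^b+F(Du^\lambda)^\tau\big)\le C.$$
By Lemma 5.1(a) and Minkowski's inequality, $\|u^\lambda-u\|_{L^\tau(B_R)}\le C\lambda$. Put $g=|\sigma(Du)|+|\sigma(Du^\lambda)|$. Using (2.1), we have on $B_R$
$$|\{w_\lambda>0\}|\le Ck^{-\tau},\qquad\|w_\lambda\|_1\le C\lambda,\qquad\|w_\lambda\|_\infty+\|w_\lambda\|_{W^{1,pb}}+\|g\|_{q'b}\le C.$$

Let $\gamma>0$ be smaller than the maximum in (5.5). We claim that, for some $\beta>0$ and some cutoff $\eta$ between $B_r$ and $B_R$,
$$\int|D\eta|\,g\,w_\lambda\le C\lambda^\beta k^{-\tau\gamma}.$$

If $\gamma<1-\frac1{q'b}$, take a standard cutoff and $\beta=1-\frac1{q'b}-\gamma$. Since $w_\lambda\le Cw_\lambda^\beta$, the claim is Hölder's inequality.

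If $\gamma<1+\frac1d-\frac{1+\theta}b$, use Lemma 2.3 with $m=q'b$ and $t=pb$. Here $\frac1m+\frac1t=\frac{1+\theta}b$.

Lemmas 5.1(c), 2.2 and 5.2 now give
$$\int_{B_r\cap\{e>C_1k\}}e+\int_{B_r\cap\{S>C_1k\}}f\le Ck^{-\tau\gamma}$$
for all $k\ge C$. Multiply by $k^{a-1}$, where $0<a<\tau\gamma$, and integrate in $k$. $\square$

**Proposition 5.4.** *Assume (5.3). Assume also that either $F(z)\le C(1+e(z))$ for all $z$, or $\theta\le1/d$. Then every power of $e$ is controlled, and $\sup_{B_1}|Du|\le C$.*

*Proof.* In the first case we may take $\tau=b$ in Lemma 5.3. Control of $e^b$ then gives control of every power of $e$ below $b+1/q$. Iterating from $b=1$ gives all powers.

Now let $\theta\le1/d$. Let $a_*$ be the supremum of those $a\ge0$ for which $e^{1+a}$ and $fS^a$ are controlled. Lemma 5.3 with $b=\tau=1$ gives $a_*\ge1/q$.

Take $0<a<a_*$ and $b=1+a$. Then $\langle Du\rangle^{pb}$ is controlled by (2.1), and
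$$f^{1+q'a}=fS^a\,\langle Du\rangle^{q'a}.$$
By Hölder's inequality, $f^\tau$ is controlled for
$$\tau=\frac{1+q'a}{1+q'a/(pb)}=\frac{b\,(1+q'a)}{1+q'(1+\theta)a}\ge1.$$
Since $\theta\le1/d$, we have $1+\frac1d-\frac{1+\theta}b\ge\frac{(1+\theta)a}b$. Lemma 5.3 therefore yields
$$a_*\ge\frac{(1+\theta)\,a\,(1+q'a)}{1+q'(1+\theta)a}=a+\frac{\theta a}{1+q'(1+\theta)a}.$$
If $a_*$ were finite, letting $a\uparrow a_*$ would give a contradiction, because $\theta>0$. So $a_*=\infty$.

In both cases (2.1) bounds $\sigma$ in $L^n(B_{3/2})$, and Proposition 3.2 gives the gradient bound. $\square$

## 6. Proofs of Theorems B and A

Subtracting a supporting affine function from $F$ does not change the minimizers. So we may assume $F\ge0=F(0)$. Then (E′) gives $F(z)\ge c|z|^p$ for $|z|\ge1$.

Conditions $(\Delta)$ and $(\nabla)$ are preserved when $F$ is replaced by a function comparable to it at infinity. For $(\nabla)$, replace $\Lambda$ by a large power of $\Lambda$. In particular both conditions survive this normalization.

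### Proof of Theorem B

After a translation, the rescaling $u(Rx)/R$ and the subtraction of a constant, we may assume that $B_4\Subset\Omega$, with $|u|\le U$ and $|D\psi|\le\ell$ in $B_4$. If there is no obstacle, take $\psi=-U-1$. Let $\rho$ be a standard radial mollifier supported in $B_1$.

*Step 1: the integrands.* For $0<\delta<1$ let $F_\delta=F*\rho_\delta+\delta\langle z\rangle^p$. Let $\widetilde F_\delta$ be $F_\delta$ minus its tangent affine function at $0$. The coefficients of this affine function are bounded in $\delta$.

The functions $\widetilde F_\delta$ satisfy the assumptions of Section 2 with uniform constants. They satisfy (4.1) uniformly if $F$ satisfies (E), and (M) uniformly if $F$ satisfies (M).

If $(\Delta)$ holds, then
$$F(z)\le F*\rho_\delta(z)\le\tfrac12F(2z)+C\le C(1+F(z)).$$
So $1+\widetilde F_\delta$ is uniformly comparable to $1+F$, and (5.3) holds uniformly.

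If $(\nabla)$ holds as well, it holds uniformly for $H=\widetilde F_\delta$. Young's inequality gives $H(z/\Lambda)\ge H(z)/\Lambda-e_H(z)$, where $e_H=H^*(DH)$. Hence $e_H(z)\ge H(z)/(2\Lambda)$ for large $|z|$, and so $H\le C(1+e_H)$.

*Step 2: the approximating solutions.* Let $u_\varepsilon=u*\rho_\varepsilon$ and $\psi_\varepsilon=\psi*\rho_\varepsilon-\varepsilon<u_\varepsilon$. Since $u_\varepsilon$ is smooth, at each point of $\partial B_3$ there are affine functions touching it from above and from below on $\overline B_3$. Their slopes are bounded by some $M_\varepsilon\ge\ell$.

We use the classical Hilbert–Haar method, that is, comparison with these affine functions and with translates; see [17, Ch. 1] and [23, Ch. IV]. It shows that the obstacle problem for $F_\delta$ in $B_3$, with boundary values $u_\varepsilon$ and obstacle $\psi_\varepsilon$, has a solution $v_\varepsilon$ with $|Dv_\varepsilon|\le M_\varepsilon$ for every $\delta$.

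On this range of gradients the operator is smooth and uniformly elliptic. So $v_\varepsilon$ is $C^1$ in $B_3$ and smooth off the contact set [23, Ch. IV]. Comparison with constants gives $|v_\varepsilon|\le U$. Choose $\delta=\delta(\varepsilon)$ so that $|F_\delta-F|\le\varepsilon$ for $|z|\le M_\varepsilon+\sup_{B_3}|Du_\varepsilon|$.

Corollary 4.2 in cases 1 and 4, and Proposition 5.4 in cases 2 and 3, give
$$\sup_{B_1}|Dv_\varepsilon|\le C,\qquad\text{with $C$ independent of }\varepsilon.$$

*Step 3: the limit.* By minimality and Jensen's inequality,
$$\int_{B_3}F(Dv_\varepsilon)\le\int_{B_3}F(Du_\varepsilon)+C\varepsilon\le\int_{B_{3+\varepsilon}}F(Du)+C\varepsilon.$$
A subsequence of $v_\varepsilon$ converges weakly in $W^{1,p}$ to some $v\in u+W^{1,p}_0(B_3)$ with $v\ge\psi$. By lower semicontinuity, $\int_{B_3}F(Dv)\le\int_{B_3}F(Du)$. Strict convexity and the minimality of $u$ force $v=u$. Hence $|Du|\le C$ a.e. in $B_1$. $\square$

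### Proof of Theorem A

By Theorem B it suffices to show that $u$ is locally bounded. We follow [19], in a form that allows an obstacle and does not use $(\Delta)$. We may assume $p<q$ and $B_2\Subset\Omega$. Put
$$J(k,r)=\int_{B_r\cap\{u>k\}}\big(1+|Du|^p+(u-k)^p\big).$$
Let $k\ge\sup_{B_2}\psi$ and $1\le r<R\le2$. Let $0\le\eta\le1$ be a cutoff between $B_r$ and $B_R$.

The function $u-\eta^q(u-k)_+$ is an admissible competitor. On $\{u>k,\ \eta>0\}$ its gradient is the convex combination
$$(1-\eta^q)Du+\eta^q\big(-q(u-k)D\eta/\eta\big).$$
Minimality, convexity and (G) give
$$\int_{\{u>k\}}\eta^qF(Du)\le C\int_{B_R\cap\{u>k\}}\big(1+|D\eta|^q(u-k)^q\big).$$
By (1.1), $W^{1,p}$ embeds in $L^q$ on spheres. Choosing $\eta$ from good radii as in Lemma 2.3, we get
$$\int|D\eta|^q(u-k)_+^q\le C(R-r)^{-C}J(k,R)^{q/p}.$$
Fix $p_1>p$ such that $W^{1,p}$ embeds in $L^{p_1}$ on balls. For $h<k\le h+1$,
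$$\int_{B_R\cap\{u>k\}}\big(1+(u-k)^p\big)\le C(k-h)^{-p_1}J(h,R)^{p_1/p}.$$

Hence $J_j=J(K+1-2^{-j},1+2^{-j})$ satisfies $J_{j+1}\le C^{j+1}J_j^{1+\varepsilon}$ whenever $J_j\le1$, for every $K\ge\sup_{B_2}\psi$. Since $J_0\to0$ as $K\to\infty$, we obtain $u\le K+1$ in $B_1$ for large $K$. The lower bound is proved in the same way, and upward variations are always admissible. $\square$

## 7. Proof of Theorem C

Suppose that $\frac1p-\frac1Q>\frac1d$, and that $F$ is convex and comparable to $\langle z\rangle^p+|z_n|^Q$. Such an $F$ satisfies $(\Delta)$ and $(\nabla)$.

Write $x=(x',x_n)$ and $\Omega=\{|x'|<1\}\times(0,1)$. Choose $\gamma$ with $d/Q<\gamma<d/p-1$, and let $g(x)=|x'|^{-\gamma}$. Then $g\in W^{1,p}(\Omega)$ has finite energy. However, $g$ is not in $L^Q$ near any point of the axis $\{x'=0\}$.

Let $u$ minimize the energy in $g+W_0^{1,p}(\Omega)$. Then $\partial_n(u-g)=\partial_nu\in L^Q(\Omega)$. Since $u-g$ vanishes on $\{x_n=0\}$, integration in $x_n$ gives $u-g\in L^Q(\Omega)$. So $u$ is unbounded near every point of the axis.

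Taking $Q=q$ proves (a).

For (b), let $Q=2p/(p+2-q)$. Then $p<Q<2$ and $\frac1p-\frac1Q=\frac{q-p}{2p}>\frac1d$. Put
$$b(z)=\langle z\rangle^{p/Q},\qquad F(z)=K\langle z\rangle^p+\big(z_n^2+b(z)^2\big)^{Q/2}.$$
We have $|Db|\le1$ and $|D^2b|\le Cb\langle z\rangle^{-2}$. The function $(s,t)\mapsto(s^2+t^2)^{Q/2}$ is convex. By the chain rule and $Q<2$, the Hessian of the second term of $F$ is a sum $P+P'$ with
$$0\le P\le Cb^{Q-2}I=C\langle z\rangle^{q-2}I,\qquad|P'|\le Cb^{Q-1}|D^2b|\le C\langle z\rangle^{p-2}.$$
For large $K$, $F$ satisfies (M). It is comparable to $\langle z\rangle^p+|z_n|^Q$, so the construction above applies. $\square$

## 8. Proof of Theorem D

We may assume $B_4\Subset\Omega$ and $|D\psi|\le\ell$ in $B_4$, with $\ell\ge1$. After subtracting $F(x,0)$,
$$F\ge c|z|^p-C,\qquad|D_zF|\le C\langle z\rangle^{q-1},\qquad|F(x,z)-F(y,z)|\le C|x-y|^\alpha\langle z\rangle^q.$$

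### The a priori estimate

Suppose first that $u$ is a locally Lipschitz minimizer in $B_3$. Constants may depend on $\|Du\|_{L^p(B_3)}$, and in case (a) on a bound $|u|\le U$.

Fix $1\le r_*<R_*<3$ and let $M=\|Du\|_{L^\infty(B_{R_*})}$. We claim that
$$\|Du\|_{L^\infty(B_{r_*})}\le\tfrac12M+C(R_*-r_*)^{-C}.\tag{8.1}$$
We may assume that $M$ is large, in particular $M\ge4n\ell$. Put
$$k_j=(2-2^{-j})\frac M{4n},\qquad r_j=r_*+2^{-j}(R_*-r_*),\qquad y_j=\frac{Y(k_j,r_j)}M.$$
Then $y_j\le y_0\le CM^{-p}\le1$. Use the notation of Section 3 with $(k,k',r,R)=(k_j,k_{j+1},r_{j+1},r_j)$. Thus $\mu\le C2^jy_j$.

On $A_s$ the translate $u(\cdot+s\xi)$ solves the equation of $F(\cdot+s\xi,\cdot)$. Test with $\eta w_s$ as in Lemma 2.2, with a standard cutoff $\eta$. By (2.2), (3.1), $Z_s\le3M$ and the Hölder condition,
$$M^{p-\kappa}\int_{B_{r+\delta}}|Dw_s|^\kappa\le C\Big(s^\alpha+\frac s\delta\Big)M^q\mu.$$
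Hölder's inequality gives $\int_{B_{r+\delta}}|Dw_s|\le CM\mu\,(\delta^{-1}M^{q-p}s^\alpha)^{1/\kappa}$. So Lemma 3.1 yields, for $0<t\le\delta$,
$$y_{j+1}\le C^{j+1}y_j\Big[\frac{y_j^{1/n}}t+\Big(\frac{M^{q-p}t^\alpha}\delta\Big)^{1/\kappa}\Big].$$
The first term in the bracket is absent if $w_t\equiv0$ for every $\xi$. If $y_j>0$, choose $t$ as follows.

- In case (a), take $t=\min\{\delta y_j^{1/(2n)},\,2U/k'\}$. The first term is either absent or equal to $\delta^{-1}y_j^{1/(2n)}$. Since $M\le C/t$, we have $M^{q-p}t^\alpha\le Ct^{p+\alpha-q}$, which is bounded by a positive power of $y_j$.
- In case (b), take $t=\delta y_j^\tau$ with $(q/p-1)/\alpha<\tau<1/n$. Use $M^{q-p}\le Cy_j^{1-q/p}$.

In both cases $y_{j+1}\le C^{j+1}(R_*-r_*)^{-1}y_j^{1+\varepsilon}$. If $M\ge C(R_*-r_*)^{-C}$, then $y_j\to0$, so $|\partial_iu|\le M/(2n)$ in $B_{r_*}$ for all $i$. This proves (8.1).

The standard absorption lemma [17, Lemma 6.1] now gives
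$$\|Du\|_{L^\infty(B_r)}\le C(r)\qquad\text{for every }r<3.\tag{8.2}$$

### Approximation

Now let $u$ be the given minimizer, and let $u_\varepsilon$ and $\psi_\varepsilon$ be as in Section 6 (with $\psi_\varepsilon\equiv-\infty$ if there is no obstacle). On $B_3$ we have $|Du_\varepsilon|\le C/\varepsilon$ in case (a), and $|Du_\varepsilon|\le C\varepsilon^{-n/p}$ in case (b). In both cases
$$\omega_\varepsilon:=\varepsilon^\alpha\sup_{B_3}\langle Du_\varepsilon\rangle^{q-p}\to0.$$
For $z=Du_\varepsilon(x)$ and $|y-x|\le\varepsilon$, the convexity of $F(y,\cdot)$ and the Hölder conditions give
$$F(y,Du(y))\ge F(x,z)+D_zF(x,z)\cdot(Du(y)-z)-C\omega_\varepsilon\langle z\rangle^{p-1}\big(\langle z\rangle+|Du(y)|\big).$$
Average in $y$ against $\rho_\varepsilon(x-y)$. The linear term vanishes. Integrating in $x$, we obtain
$$\limsup_{\varepsilon\to0}\int_{B_3}F(x,Du_\varepsilon)\le\int_{B_3}F(x,Du).\tag{8.3}$$

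For $0<\delta<1/2$ define
$$F_\delta(x,z)=G_\delta(x,z,\langle z\rangle)+\delta\langle z\rangle^q,\qquad G_\delta(x,z,t)=\iint F(x+\delta y,z+\delta t\zeta)\rho(y)\rho(\zeta)\,dy\,d\zeta.$$
The function $G_\delta$ is convex in $(z,t)$ and even in $t$, hence nondecreasing for $t\ge0$. Also $\langle\cdot\rangle$ is convex, and the map $z\mapsto z+\delta\langle z\rangle\zeta$ shrinks distances by at most a factor of $2$. These facts show that $F_\delta$ satisfies (E′) uniformly in $\delta$. The coercivity bound and the growth and Hölder bounds on $D_zF_\delta$ are also uniform.

For fixed $\delta$, the integrand $F_\delta$ is smooth and has standard $q$-growth:
$$c_\delta\langle z\rangle^{q-2}I\le D_z^2F_\delta\le C_\delta\langle z\rangle^{q-2}I,\qquad|D_xD_zF_\delta|\le C_\delta\langle z\rangle^{q-1}.$$
Its minimizer $v_\varepsilon$ in $u_\varepsilon+W_0^{1,q}(B_3)$ with obstacle $\psi_\varepsilon$ is therefore locally Lipschitz; see [9] and [11, Proposition 6.1].

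Choose $\delta=\delta(\varepsilon)\to0$ so that $\int_{B_3}F_\delta(x,Du_\varepsilon)\le\int_{B_3}F(x,Du_\varepsilon)+\varepsilon$. By (8.3), $v_\varepsilon$ is bounded in $W^{1,p}(B_3)$.

In case (a), comparison with truncations gives $\int_{\{|v_\varepsilon|>k\}}|Dv_\varepsilon|\le C|\{|v_\varepsilon|>k\}|$ for $k\ge\|u\|_{L^\infty(B_4)}$. By Sobolev's inequality, $I(k)=\int(|v_\varepsilon|-k)_+$ satisfies $I\le C(-I')^{1+1/n}$ for these $k$. Hence $v_\varepsilon$ is uniformly bounded.

So in both cases (8.2) holds for $v_\varepsilon$, uniformly in $\varepsilon$. A subsequence converges weakly to a locally Lipschitz $v\in u+W_0^{1,p}(B_3)$ with $v\ge\psi$.

Finally, $F_\delta\to F$ locally uniformly and $F_\delta\ge-C$. Apply lower semicontinuity on $B_r$, use (8.3), and let $r\uparrow3$. This gives $\int_{B_3}F(x,Dv)\le\int_{B_3}F(x,Du)$. By strict convexity, $v=u$. $\square$
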